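# Block Spins and the 1/S Expansion of the Quantum 2D-AF Heisenberg Model to All Orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spin-wave series of the spin-$S$ Heisenberg antiferromagnet is an asymptotic expansion to all orders in $1/S$. The result holds at zero temperature and in the thermodynamic limit, on the square lattice and in every higher dimension, uniformly as the staggered field is removed. We first obtain exact bounds on block spins and then derive the expansion from them. In 2D the energy per site is $-2S(S+0.158+0.0062/S+O(S^{-2}))$ and the staggered magnetization is $S-0.1966+O(S^{-2})$. These exact expansions replace the Block RG estimates of the same quantities.

## I. Introduction: Brief History of the Semiclassical Expansion

In his El Escorial notes [1], Martín-Delgado applied real-space Renormalization Group methods to free and to interacting lattice Hamiltonians. For the free chain, the Density Matrix RG [2] already reproduces the exact levels tabulated there. The furthest-reaching result of [1], obtained with Sierra, concerns the 2D antiferromagnetic (AF) Heisenberg model with arbitrary spin. A Block RG (BRG) with 5-site blocks sends $S$ to $3S$, so the model flows to its classical limit. The resulting energy per site and staggered magnetization behave as

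$$e^{BRG}=-2S\Big(S+\frac{0.0223}{S}+\cdots\Big),\qquad M^{BRG}=S-0.2+\frac{0.06}{S}+\cdots\tag{1}$$

The truncation behind (1) comes with no error estimate. Our purpose is to find the true expansions, to every order and with proof.

Eq. (1) was compared in [1] with the spin-wave theory of Anderson and Kubo [3], which has been carried to second order by Oguchi [4] and to third order in [5]. That theory is itself formal. It expands the Holstein–Primakoff square roots [6] in an infinite gapless system, and its standing rests on agreement with numerical work, most recently [7].

Much less has been proved. Reflection positivity gives Néel order in 2D for $S\ge1$ [8–11]. The case $S=1/2$ has just been settled by Chadha et al. [12] with a computer-assisted bootstrap. For large $S$ in 2D, Anderson's energy bounds [13] and the inequalities collected by Momoi [14] give

$$-2S\big(S+\tfrac14\big)\le e\le-2S^2,\qquad S-0.354+O(1/S)\le M\le S.\tag{2}$$

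Sum rules [14,15] also fix the transverse structure factor and the single-mode energy to leading order in $S$. For the ferromagnet, whose ground state is explicit, the first spin-wave terms of the thermodynamics have been derived [16]. We know of no earlier proof of the $1/S$ series of the antiferromagnet.

The closest precedents concern classical spins. Bricmont et al. [17] proved that the low-temperature series of the plane rotator is asymptotic. Giuliani and Ott [18] extended their method to $O(N)$ models in $d\ge3$, previously treated by Balaban's multiscale analysis, and asked for quantum counterparts. From [17,18] we take the combination of infrared bounds with regularized integration by parts. From [18] we also take the idea of expanding in one azimuthal angle only and reaching the other transverse component by symmetry.

The quantum problem has two further difficulties. Products of non-commuting spins at unequal times must be bounded uniformly in $S$, which we do in Sections III and IV. Moreover, both Goldstone modes are carried by a single pair of conjugate variables. We separate them with a momentum selection rule in Sections V and VI.

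## II. Review of the Model and Statement of the Result

Consider a periodic hypercubic lattice $\Lambda$ in dimension $d\ge2$, with $N=L^d$ sites and $L$ a power of 2. The Hamiltonian is

$$H=\sum_{\langle xy\rangle}{\bf S}_x\cdot{\bf S}_y-hS\sum_x(-1)^xS^3_x,\qquad 0<h\le1.\tag{3}$$

In terms of the rotated spins ${\bf s}_x=((-1)^xS^1_x,\,S^2_x,\,(-1)^xS^3_x)$ it reads

$$H=-\sum_{\langle xy\rangle}(s^1_xs^1_y-s^2_xs^2_y+s^3_xs^3_y)-hS\sum_xs^3_x.\tag{4}$$

We introduce

$$\epsilon=1/S,\qquad X=\sqrt\epsilon\,s^1,\qquad P=\sqrt\epsilon\,s^2,\qquad n=S-s^3.\tag{5}$$

At each site these operators satisfy

$$[X,P]=i(1-\epsilon n),\quad[n,X]=-iP,\quad[n,P]=iX,\quad X^2+P^2=2n+1-\epsilon n^2.\tag{6}$$

Up to a constant, $\epsilon H$ equals

$$K=\sum_{\langle xy\rangle}(-X_xX_y+P_xP_y+n_x+n_y-\epsilon n_xn_y)+h\sum_xn_x.\tag{7}$$

We shall use the following objects:

- ${\cal A}$: the algebra of polynomials in $\epsilon,X_x,P_x,n_x$ with $S$-independent coefficients, subject to (6). Different sites commute.
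- $z=(x,\tau)$: a site and an imaginary time. We write $\int dz=\sum_x\int d\tau$.
- $A(z)=e^{\tau K}A_xe^{-\tau K}$, where $A_x$ is the translate of $A\in{\cal A}$.
- $\langle A_1(z_1)\cdots A_r(z_r)\rangle$: the time-ordered ground state expectation. Factors at equal times keep their written order.
- $D=\max|\tau_i-\tau_j|$: the time span of such a correlator.
- $C$: a constant independent of $S$, $h$, $L$ and the points $z_i$. It may depend on $d$, on the elements of ${\cal A}$ involved and on the order of the expansion.

At fixed $S$ and $h$, the correlators and their time derivatives are bounded uniformly in $L$ for each ordering of the times. They therefore converge along a subsequence $L\to\infty$, and any such limit may be used.

The result is as follows. *For every $m\ge1$ and $A_1,\dots,A_r\in{\cal A}$ there are $S$-independent coefficients $c_k(h;z_1,\dots,z_r)$, with $|c_k|\le C(1+D)$, such that in the thermodynamic limit*

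$$\Big|\langle A_1(z_1)\cdots A_r(z_r)\rangle-\sum_{k<m}\frac{c_k}{S^k}\Big|\le\frac{C(1+D)}{S^m}\tag{8}$$

*for all $S$, all $0<h\le1$ and all $z_i$. The $c_k$ are the coefficients of spin-wave perturbation theory.*

*For the energy and the staggered magnetization every coefficient has a finite limit as $h\to0$. These limits form the complete asymptotic series of the zero-field energy per site $e(S)$ and of the spontaneous staggered magnetization $M(S)$. They begin with*

$$e(S)=-d(S+b)^2+O(1/S),\qquad M(S)=S-\nu+O(1/S^2).\tag{9}$$

Here $\gamma=\frac1d\sum_\mu\cos k_\mu$, $\int_{\bf k}$ is the average over the Brillouin zone, and

$$2b=1-\int_{\bf k}\sqrt{1-\gamma^2},\qquad 2\nu+1=\int_{\bf k}\frac1{\sqrt{1-\gamma^2}}.\tag{10}$$

## III. Block Spins and the Flow to the Classical Limit

We begin in finite volume. Let $a$ be 1 or 3, and let $t^\pm$ be the ladder operators of $s^a$. Thus $t^\pm=s^1\pm is^2$ for $a=3$ and $t^\pm=s^3\mp is^2$ for $a=1$. In the basis that diagonalizes all the $s^a_x$,

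$$H=\text{diagonal}-\frac12\sum_{\langle xy\rangle}(t^+_xt^+_y+t^-_xt^-_y)-\delta_{a,1}\frac{hS}2\sum_x(t^+_x+t^-_x).\tag{11}$$

With the usual phases, $e^{-\tau H}$ has non-negative entries in *both* bases. For $a=1$ the field connects all configurations. By the Perron–Frobenius theorem, the ground state $\Omega$, of energy $E_0$, is unique and strictly positive in that basis. Being unique, it can also be chosen non-negative in the basis $a=3$.

The only result on the model that we import is Gaussian domination [8,10]. For $a=1,3$ and any real function $v$,

$$H-\sum_{\langle xy\rangle}(v_x-v_y)(s^a_x-s^a_y)+\frac12\sum_{\langle xy\rangle}(v_x-v_y)^2\ \ge\ E_0.\tag{12}$$

Its proof uses that $s^1$, $s^3$ and $is^2$ are real matrices. It allows any real one-site term that is the same at all sites, such as our field (see also [14]).

Let $Y=\sum_xf_xs^a_x$ with $f$ real and $\sum f_x=0$. Taking $v=\lambda(-\Delta)^{-1}f$, with $\Delta$ the lattice Laplacian, gives for all real $\lambda$

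$$H-\lambda Y\ge E_0-\tfrac12\kappa\lambda^2,\qquad\kappa=(f,(-\Delta)^{-1}f).\tag{13}$$

We turn (13) into a bound on all moments of $Y$, in the spirit of Herbst's argument in probability [19]. Put $F(t)=\ln\langle e^{tY}\rangle$ and let $\Psi\propto e^{tY/2}\Omega$ be normalized. Then $F'(t)=\langle Y\rangle_\Psi$.

The vector $\Psi$ is an eigenvector of $e^{tY/2}He^{-tY/2}$ with eigenvalue $E_0$. The Hermitian part of this operator is (11), with the bond terms multiplied by $\cosh\frac t2(f_x+f_y)$ and the last terms by $\cosh\frac t2f_x$. Subtracting it from $H$ we get, for any real $f$,

$$\langle H-E_0\rangle_\Psi\le CS^2t^2\|f\|_2^2\qquad\text{if }|t|\,\|f\|_\infty\le1.\tag{14}$$

Now take the expectation of (13) in $\Psi$ and optimize $\lambda$. This gives $F'(t)^2\le2\kappa\langle H-E_0\rangle_\Psi$, and hence

$$F(t)\le CS\sqrt\kappa\,\|f\|_2\,t^2\qquad\text{if }|t|\,\|f\|_\infty\le1.\tag{15}$$

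Let $s^a(B)$ be the average of $s^a_x$ over a cubic block $B$ whose side $\ell$ is a power of 2. One blocking step embeds $B$ in a block $B'$ of side $2\ell$. For $Y=s^a(B)-s^a(B')$ we have $\|f\|_2\le\ell^{-d/2}$ and $\|f\|_\infty\le\ell^{-d}$. The Poincaré inequality on $B'$ gives $\kappa\le C\ell^{2-d}$.

Eq. (15) at $t=\pm\frac12(S\ell^{1-d})^{-1/2}$ then yields $\|Y\|_p\equiv\langle|Y|^p\rangle^{1/p}\le C_p(S\ell^{1-d})^{1/2}$. Since $d\ge2$, the successive blocking steps form a convergent geometric series:

$$\|s^a(B)-s^a(\Lambda)\|_p\le C_p\sqrt S\,\ell^{-(d-1)/2}.\tag{16}$$

The last block, $\Lambda$ itself, is controlled by the field.

- Take $Y=s^1(\Lambda)$. The exchange part of (4) is invariant under rotations about axis 2. Thus $H-\lambda Y$ is equivalent to (4) with a field of strength $(h^2S^2+\lambda^2/N^2)^{1/2}$, and the inequality in (13) holds with $\kappa=1/(hN)$. By (15), all moments of $s^1(\Lambda)$ vanish as $N\to\infty$.
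- Take $Y=-s^3(\Lambda)$. Then $H-hSNY$ is the zero-field Hamiltonian. It is $\ge E_0$ because $E_0$ is even and concave in $h$. By (14), $hSNF'(t)\le CS^2t^2/N$, so $F(\sqrt N)\le CS/(h\sqrt N)$. The probability that $s^3(\Lambda)\le-S/4$ therefore tends to zero.

Combining these facts with (16), we obtain in the thermodynamic limit, for every $p$,

$$\|X(B)\|_p\le C_p\,\ell^{-(d-1)/2},\qquad{\rm Prob}(s^3_x<-S/2)\le C_pS^{-p}.\tag{17}$$

This is an exact counterpart of the flow found in [1]. A block of side $\ell$ departs from the Néel axis by an angle of order at most $(S\ell^{d-1})^{-1/2}$. From now on all correlators are taken in the thermodynamic limit.

## IV. The Role of Positivity at Unequal Times

Write $A\preceq A'$ if, in the $s^3$ basis, each entry of $A$ is bounded in modulus by the corresponding entry of $A'$. Since $\Omega$ and $e^{-\tau K}$ are non-negative there, replacing every factor of a correlator by a dominating one gives an upper bound on its modulus. In particular $P\preceq X$ and $X\preceq X$.

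Once only $X$'s are left we pass to the $s^1$ basis, where they are diagonal. There $\Omega(\sigma)^{-1}e^{-\tau\epsilon(H-E_0)}(\sigma,\sigma')\Omega(\sigma')$ is the transition matrix of a Markov chain with stationary law $\Omega^2$. A correlator of $X$'s is an expectation in this chain, so Hölder's inequality applies. Both steps survive the limit $L\to\infty$. From (17) with $\ell=1$ we get

$$|\langle O\rangle|\le C\quad\text{for any product $O$ of $X$'s and $P$'s at arbitrary points.}\tag{18}$$

For a smooth function $w({\bf k})$, let $wA$ be the spatial convolution of $A_x$ with the Fourier coefficients of $w$. Fix a smooth function $\vartheta$ supported in $|{\bf k}|<1$ and equal to 1 near the origin, and set $\vartheta_R({\bf k})=\vartheta(R{\bf k})$.

The kernel of $\vartheta_R$ is bounded by $CR^{-d}(1+|x|/R)^{-d-1}$. It is thus dominated by a combination, of bounded total weight, of averages over blocks of side $\ell\in[R,2R)$. The same two steps and (17) give

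$$|\langle(\vartheta_R\psi)(z)\,O\rangle|\le CR^{-1/2},\qquad\psi=X,P.\tag{19}$$

The operator $n$ needs more care, because $X$ and $P$ are also small near the wrong pole of the sphere. Let $\Pi_x$ project on $n_x>S$. We have $X^2+P^2\ge3S/4$ on states with $|s^3|\le S/2$. Hence (17) and (18) imply $\langle\Pi_x\rangle\le C_pS^{-p}$ for all $p$. We claim that

$$|\langle\Pi_x(\tau)\,O\rangle|\le C_pS^{-p}(1+D).\tag{20}$$

If $\tau$ is later than all the times in $O$, this follows from the Schwarz inequality and $\|X\|=\|P\|=\sqrt S$. Now move $\tau$ backwards. The derivative of the correlator involves $[K,\Pi_x]$, and there is a jump each time $\tau$ crosses a factor of $O$. Every such term contains $[\Pi_x,X_x]$ or $[\Pi_x,P_x]$, multiplied by $X$'s and $P$'s.

These commutators only connect $n=\lfloor S\rfloor$ with $\lfloor S\rfloor+1$. The diagonal entries of $2X^2$ are $2n+1-\epsilon n^2$, which is at least $S$ on those two states. Both commutators are therefore $\preceq(2\epsilon X^2)^pX$. By (18) the derivative and the jumps are $O(S^{-p})$, which proves (20).

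The same diagonal entries show that $n\preceq2X^2+2S\Pi$. Insert this for every $n$ in a correlator. In each term containing projectors, keep one and replace the others by 1. Eqs. (18) and (20) then give, for all $A_i\in{\cal A}$ and all $p$,

$$|\langle A_1(z_1)\cdots A_r(z_r)\rangle|\le C_p(1+S^{-p}D).\tag{21}$$

## V. Angle Variables and the Equations of Motion

Eq. (21) allows us to use formal power series, provided we truncate them. Let ${\cal W}$ be the algebra of formal series in $\epsilon$ whose coefficients are polynomials in canonical pairs, $[\phi_x,P_x]=i$. Villain's representation [20] is

$$\epsilon(s^3\pm is^1)=e^{\pm i\sqrt\epsilon\phi/2}\,\rho(P)\,e^{\pm i\sqrt\epsilon\phi/2},\qquad\rho(P)=\sqrt{(1+\epsilon/2)^2-\epsilon P^2}.\tag{22}$$

It expresses $X=\phi+O(\epsilon)$ and $n=\frac12(\phi^2+P^2-1)+O(\epsilon)$ as elements of ${\cal W}$. They satisfy (6), as one checks with $e^{iu\phi}Pe^{-iu\phi}=P-u$. We thus have a homomorphism $\iota:{\cal A}\to{\cal W}$.

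Setting $\epsilon=0$ in (6) eliminates $n$ and leaves canonical pairs, so $\iota$ is an isomorphism modulo $\epsilon$. Suppose that $\iota(A)\in\epsilon^q{\cal W}$. Then $A=\epsilon A'$, and $\iota(A')\in\epsilon^{q-1}{\cal W}$ because $\epsilon$ can be cancelled in ${\cal W}$. By iteration, $A\in\epsilon^q{\cal A}$.

Fix $q$. Inverting the series for $X$ gives a polynomial in $X_x,P_x,\epsilon$ whose image is $\phi_x$ modulo $\epsilon^q$. From now on $\phi_x$ denotes this polynomial. *Every identity in ${\cal W}$, truncated at order $q$, is then an operator identity up to an element of $\epsilon^q{\cal A}$.*

With $\eta=\phi_x-\phi_y$, the bond term of (7) becomes

$$P_xP_y+\frac1\epsilon\Big[1-\frac12\sum_\pm e^{\pm i\sqrt\epsilon\eta/2}\rho(P_x)\rho(P_y)e^{\pm i\sqrt\epsilon\eta/2}\Big]=-1+\frac{(P_x+P_y)^2+\eta^2}2+\sum_{k\ge1}\epsilon^kK^{(k)}_{xy}.\tag{23}$$

We call $P$ and the differences $\nabla_\mu\phi_x=\phi_{x+e_\mu}-\phi_x$ *invariant fields*, since a uniform shift of $\phi$ leaves them unchanged. We denote them by $\zeta$.

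Each $K^{(k)}_{xy}$ is a combination of products of an even number of invariant fields, and it commutes with $P_x+P_y$. Commuting it with $\phi_x$ or $P_x$ deletes one factor. Therefore, modulo $\epsilon^q{\cal A}$,

$$\begin{aligned}[K,\phi_x]&=-i(\alpha P)_x+i\sum_{k=1}^{q-1}\epsilon^kV^{(k)}_P(x)+i\epsilon hU_P(x),\\ [K,P_x]&=i(\beta\phi)_x+i\sum_{k=1}^{q-1}\epsilon^k\sum_\mu\big[V^{(k)}_{\nabla_\mu\phi}(x)-V^{(k)}_{\nabla_\mu\phi}(x-e_\mu)\big]-i\epsilon hU_\phi(x).\end{aligned}\tag{24}$$

*Each vertex $V^{(k)}_\zeta$ is a combination of products of an odd number of invariant fields.* The elements $U_P,U_\phi\in{\cal A}$ come from the field term, and we have set

$$\alpha=2d(1+\gamma)+h,\qquad\beta=2d(1-\gamma)+h,\qquad\omega=\sqrt{\alpha\beta}.\tag{25}$$

The free propagator of the pair $(\phi,P)$ is

$$G({\bf k},\tau)=\frac{e^{-\omega|\tau|}}2\begin{pmatrix}\alpha/\omega&i\,{\rm sgn}\,\tau\\-i\,{\rm sgn}\,\tau&\beta/\omega\end{pmatrix}.\tag{26}$$

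Its entries involving $\nabla_\mu\phi$ are defined by taking differences. At $h=0$ it is singular at ${\bf k}=0$ and at ${\bf Q}=(\pi,\dots,\pi)$. We shall use it only away from ${\bf Q}$.

Call a smooth function $\chi({\bf k})$ a *filter* if it equals 1 near 0 and vanishes near ${\bf Q}$. For large $R$ put

$$w=\chi-\vartheta_R=\chi(1-\vartheta_R),\qquad G^w=wG,\qquad\xi=\min(R,h^{-1/2}).$$

On the support of $\chi$, $\alpha$ is of order 1, while $\beta$ and $\omega^2$ are of order $|{\bf k}|^2+h$.

If $R\le h^{-1/2}$, we split $w$ smoothly into shells $|{\bf k}|\sim1/\ell$, with dyadic $\ell\le C\xi$. If $R>h^{-1/2}$, we split $\chi$ into such shells and a last ball $|{\bf k}|\le C/\xi$, for which $\ell=\xi$. The remaining factor $1-\vartheta_R$ has a kernel of bounded $\ell^1$ norm and only changes the constants in the norms below.

Let $j=0,1,2$ be the number of invariant fields among the two indices of $G$. On each piece $\omega\sim1/\ell$, the entry of $G$ is at most $C\ell^{1-j}e^{-|\tau|/C\ell}$, and each ${\bf k}$-derivative costs a factor $C\ell$. Integrating by parts in ${\bf k}$, that piece is bounded in real space by

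$$C\,\ell^{1-j-d}\,(1+|x|/\ell)^{-d-1}\,e^{-|\tau|/C\ell}.\tag{27}$$

Summing over $\ell$ and using $d\ge2$, we obtain the space-time norms

$$\|G^w\|_\infty\le C,\qquad\|G^w\|_2\le C\ \ (j\ge1),\qquad\|G^w\|_1\le\begin{cases}C\xi^2&j=0,\\ C\xi&j=1,\\ C\ln2\xi&j=2.\end{cases}\tag{28}$$

They remain valid with an extra weight $e^{|\tau|/C\xi}$.

We can now integrate (24). Let $O=\prod_i\psi_i(z_i)$ be a product of $\phi$'s and $P$'s, and let $O_i$ be $O$ with its $i$-th factor removed. Define

$${\cal L}=\begin{pmatrix}0&-i\alpha\\ i\beta&0\end{pmatrix},\qquad{\cal J}=\begin{pmatrix}0&i\\-i&0\end{pmatrix}.$$

Apply $\partial_\tau-{\cal L}$ to the bounded vector $(\langle\phi(z)O\rangle,\langle P(z)O\rangle)$. Up to order $\epsilon^q$, the result consists of the nonlinear terms of (24) and the contact terms ${\cal J}_{\psi\psi_i}\delta(z-z_i)\langle O_i\rangle$. Since $(\partial_\tau-{\cal L})G={\cal J}\delta$ and ${\cal J}^2=1$, convolution with $G^w{\cal J}$ gives the Schwinger–Dyson equation

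$$\begin{aligned}\langle(w\psi)(z)\,O\rangle={}&\sum_iG^w_{\psi\psi_i}(z-z_i)\langle O_i\rangle+\sum_{k=1}^{q-1}\epsilon^k\sum_\zeta\int dy\,G^w_{\psi\zeta}(z-y)\langle V^{(k)}_\zeta(y)\,O\rangle\\&+\epsilon h\sum_{\psi'=\phi,P}\int dy\,G^w_{\psi\psi'}(z-y)\langle U_{\psi'}(y)\,O\rangle+{\cal R}.\end{aligned}\tag{29}$$

Here $y$ is a space-time point, and the divergence in (24) has been summed by parts. Eqs. (21) and (28) give

$$|{\cal R}|\le C_p\epsilon^qR^2\big(1+S^{-p}(D+R)\big).$$

Eq. (29) is derived for distinct times. It extends to equal times by taking limits in the written order. By linearity it also holds when some of the fields are $\nabla_\mu\phi$.

## VI. The Expansion to All Orders

A direct iteration of (29) fails. To make (19) small, $R$ must be a high power of $S$, and then $\|G^w_{\phi\zeta}\|_1$ overwhelms the factor $\epsilon$. We shall see that this loss is never incurred at any relevant order.

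Take a large $S_0$. For a function $F$ of the spin, let $|F|_m$ be its distance from the polynomials in $1/S$ of degree $<m$, in the supremum norm over $S_0\le S\le4S_0$. Thus $|F|_0=\sup|F|$. This is a seminorm, and $|\epsilon F|_m\le S_0^{-1}|F|_{m-1}$. We shall prove by induction on $m$ that

$$\big|\langle A_1(z_1)\cdots A_r(z_r)\rangle\big|_m\le C(\ln S_0)^C\,S_0^{-m}\tag{30}$$

whenever the times are bounded by a fixed power of $S_0$. The power is arbitrary, and $C$ may depend on it.

The case $m=0$ is (21). Assume (30) for $m-1$, and call $F$ *harmless* if $|F|_m$ obeys the bound in (30). We have three rules:

- (a) A function bounded by $CS_0^{-m}$ is harmless.
- (b) A correlator multiplied by $\epsilon^k$, $k\ge1$, is harmless, by the induction hypothesis.
- (c) A superposition of uniformly harmless functions is harmless if its weights are independent of $S$ and have total mass $\le C(\ln S_0)^C$.

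We choose

$$R=S_0^{2m},\qquad R'=S_0^{6m},\qquad q=15m.$$

Time integrals against propagators with cutoff $R$ or $R'$ are truncated at $R^2$ or $R'^2$, respectively. The errors are smaller than any power of $1/S_0$, by (21) and the exponential weight in (28). All times then remain bounded by powers of $S_0$.

**Reduction to one Goldstone mode.** By (b), each factor may be changed modulo $\epsilon$. It is therefore enough to treat products of $X$'s and $P$'s, and $X$ may be exchanged with $\phi$. We use a second induction, on the number of factors. The empty product is a constant and is harmless.

Write the product as $\psi(z)O$, and choose a filter with $\chi({\bf k})+\chi({\bf k}+{\bf Q})=1$. The rotation $\exp(\frac{i\pi}2\sum_xS^3_x)$ commutes with $H$ and preserves its unique ground state. Up to signs, it sends $X_x$ to $(-1)^xP_x$ and $P_x$ to $(-1)^xX_x$. Hence

$$\langle((1-\chi)\psi)(z)\,O\rangle=\pm\langle(\chi\tilde\psi)(z)\,\tilde O\rangle,$$

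where the tilde exchanges $X$ and $P$. So we need only consider $\langle(\chi\psi)(z)O\rangle$.

Split $\chi=\vartheta_R+w$. The first part is harmless by (19). In the second we replace every $X$ by $\phi$ and apply (29). The contractions are harmless, having fewer factors. The field term is harmless by (b) and (c), because $h\xi^2\le1$. The remainder is harmless by (a).

The vertex terms are left. Call *cluster* a product $\Gamma$ of invariant fields at arbitrary points, and let $\Gamma[y]$ be its translate by $y$. The vertex terms are combinations of $\epsilon^k\Phi(\Gamma)$, where $k\ge1$, $\Gamma$ has an odd number $r$ of factors, and

$$\Phi(\Gamma)=\int dy\,f(y)\,\langle\Gamma[y]\,O\rangle.\tag{31}$$

Here $f(y)$ is the truncated kernel $G^w_{\psi\zeta}(z-y)$. By (28),

$$\|f\|_2\le C,\qquad\|f\|_1\le C\min(R,h^{-1/2}).\tag{32}$$

Its spatial Fourier transform vanishes within some fixed distance $\delta<1$ of ${\bf Q}$.

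**The selection rule.** We claim that *$\epsilon^k\Phi(\Gamma)$ is harmless for every $k\ge1$ and every odd cluster, uniformly in the positions of its factors.*

For $k\ge3m$ this follows from (18), (32) and (a). For the remaining $k$ we argue by downward induction on $k$ and, at fixed $k$, by upward induction on $r$.

Choose a filter $\chi'$ such that $u=1-\chi'$ is supported at distance less than $\delta/r$ from ${\bf Q}$. Expand

$$\prod_{i=1}^r\zeta_i=\prod_{i=1}^r(u\zeta_i)+\sum_{i=1}^r\Big[\prod_{l<i}(u\zeta_l)\Big](\chi'\zeta_i)\Big[\prod_{l>i}\zeta_l\Big].$$

The total momentum of the first product lies within $\delta$ of $r{\bf Q}$, and $r{\bf Q}\equiv{\bf Q}$ *because $r$ is odd*. The spatial sum of $f(y)$ against the $r$ kernels of $u$ therefore vanishes identically, and this product does not contribute to $\Phi$.

The kernel of $u$ is summable. So the other terms are bounded superpositions of $\Phi\big((\chi'\zeta)(z')\,\Gamma'\big)$, where $\Gamma'$ is a cluster with $r-1$ factors.

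Split $\chi'=\vartheta_{R'}+w'$. The first part contributes at most $C\|f\|_1R'^{-1/2}\le CS_0^{-m}$. For $\zeta=P$ this is (19). For $\zeta=\nabla_\mu\phi$ it follows from (18), since the kernel of $\vartheta_{R'}\nabla_\mu$ has $\ell^1$ norm $O(1/R')$.

To the second part we apply (29), with $w'$ in place of $w$ and $\Gamma'[y]O$ in place of $O$. There are five kinds of terms, each carrying the prefactor $\epsilon^k$:

1. *Contraction with a factor of $\Gamma'$.* The propagator is bounded and independent of $y$. It multiplies $\Phi$ of a cluster with $r-2$ factors, which is harmless by the induction on $r$. For $r=1$ there is no such term.

2. *Contraction with a factor of $O$.* A correlator is integrated against $f(y)\,G^{w'}_{\zeta\psi_i}(y+z'-z_i)$. This weight has mass at most $\|f\|_2\|G^{w'}_{\zeta\psi_i}\|_2\le C$, so (b) and (c) apply.

3. *A new vertex.* After a shift of the integration variable, this term is
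$$\epsilon^{k'}\int dz''\,G^{w'}_{\zeta\zeta'}(z'-z'')\,\Phi\big(V^{(k')}_{\zeta'}(z'')\,\Gamma'\big),\qquad k'\ge1.$$
The new clusters are again odd, and the power of $\epsilon$ has increased. Both indices of the propagator are invariant fields, so its mass is $O(\ln S_0)$. The induction on $k$ and (c) apply.

4. *The field term.* Its weight has mass $h\|f\|_1\|G^{w'}_{\zeta\psi'}\|_1\le Ch\cdot h^{-1/2}\cdot h^{-1/2}=C$, so (b) and (c) apply.

5. *The remainder.* It is at most $CS_0^{-q}R\,R'^2=CS_0^{-m}$.

This proves the claim, and with it (30).

**From approximating polynomials to a series.** Let $F(S)$ be any correlator. For all large $S_0$,

$$|F|_{m+1}\le C(1+D)\,S_0^{-m-1/2}.$$

If $D\le S_0^{m+1}$, this is (30) after a shift of the times. Otherwise it is (21) with $p=m+1$.

We now use a standard dyadic argument of Campanato type. Take $S_0=2^j$ with $j\ge j_0$ and $2^{j_0}\ge m$, and let $\pi_j$ be a best approximating polynomial of degree $\le m$. The difference $\pi_j-\pi_{j+1}$ is at most $C(1+D)S_0^{-m-1/2}$ at the $m+1$ integers $S=S_0(2+l\,2^{-j_0})$, $0\le l\le m$.

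Lagrange interpolation in the variable $S_0/S$ shows that the coefficient of $S^{-k}$ in this difference is at most $C(1+D)S_0^{k-m-1/2}$. For $k\le m$ this is summable over $j$. The coefficients of $\pi_j$ thus converge, at the same rate, to numbers $c_k$.

Interpolation at $j=j_0$ and (21) give $|c_k|\le C(1+D)$. It follows that

$$\Big|F-\sum_{k\le m}c_kS^{-k}\Big|\le C(1+D)S^{-m-1/2},$$

the finitely many small spins being covered by (21). Moving the term $k=m$ into the error gives (8).

## VII. Ground State Energy and Staggered Magnetization

It remains to identify the coefficients. From (6) and (7), the exact equations of motion are

$$[K,X_x]=-i(\alpha P)_x+i\epsilon W_P(x),\qquad[K,P_x]=i(\beta X)_x-i\epsilon W_X(x),$$

where, with $x'$ running over the neighbours of $x$,

$$W_P(x)=\sum_{x'}(n_xP_{x'}+n_{x'}P_x),\qquad W_X(x)=\sum_{x'}(n_{x'}X_x-n_xX_{x'}).\tag{33}$$

At fixed $h>0$ the propagator (26) decays exponentially and no filter is needed. We now label its rows and columns by $X,P$. For a product $O$ of $X$'s and $P$'s, the derivation of (29) gives the exact equation

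$$\langle\psi(z)O\rangle=\sum_iG_{\psi\psi_i}(z-z_i)\,\langle O|_{\psi_i\to1-\epsilon n}\rangle+\epsilon\sum_{\psi'=X,P}\int dy\,G_{\psi\psi'}(z-y)\langle W_{\psi'}(y)O\rangle.\tag{34}$$

By (8) we may expand under the integral. The last relation in (6) eliminates $n$ order by order. Eq. (34) then determines every $c_k$ uniquely, by induction on $k$ and on the number of factors. At order zero it is Wick's rule.

For $h>0$ every diagram of the Holstein–Primakoff perturbation series is absolutely convergent. Order by order, that series obeys (6) and the same equations of motion, and hence (34). Its coefficients are therefore our $c_k$.

Now let $h\to0$ at fixed $S$. The ground state energy per site is concave in $h$, and $-S\langle s^3_x\rangle$ lies between its one-sided derivatives. So $\langle s^3_x\rangle$ tends to the spontaneous staggered magnetization $M(S)$, whatever subsequence of volumes was chosen. Likewise, $d\langle{\bf S}_x\cdot{\bf S}_{x'}\rangle$ tends to $e(S)$.

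The coefficients and the remainders in (8) are bounded uniformly in $h$. Any limit point of the coefficients thus gives an asymptotic expansion of $M(S)$ or $e(S)$. Such an expansion is unique, so the coefficients converge. In particular, *the spin-wave series for $e$ and $M$ are free of infrared divergences at every order.* The first terms, Eq. (9), are computed in the Appendix.

On the square lattice the integrals (10) have the known values $2b=0.15795$ and $\nu=0.19660$ [3–5]. Therefore

$$e(S)=-2S\Big(S+0.15795+\frac{0.00624}S+O(S^{-2})\Big),\qquad M(S)=S-0.19660+O(S^{-2}).\tag{35}$$

Table I compares (35) with (1) and (2). The term linear in $S$, whose absence from the BRG energy was noted in [1], is present in the exact energy with its spin-wave value. The BRG spin reduction $0.2$ is too large by 1.7%, and the BRG term $0.06/S$ has no counterpart in the exact magnetization.

The result has two limitations. We do not claim that the series converge. Nor have we evaluated the constants $C$, so (8) supplies no numerical error bar at $S=1/2$, where [7] and [12] remain the references.

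## Appendix: Second Order Formalism for the Two-Point Function

We work first at $h>0$. Let $x,x'$ be neighbours, and denote by $\nu_h$ and $g_h$ the zeroth-order values of $\langle n_x\rangle$ and $\langle X_xX_{x'}\rangle$. Since $G_{PP}({\bf k})=G_{XX}({\bf k}+{\bf Q})$, we have at zeroth order and equal times

$$\langle X_x^2\rangle=\langle P_x^2\rangle=\nu_h+\tfrac12,\qquad\langle P_xP_{x'}\rangle=-g_h,\qquad\langle X_xP_{x'}\rangle=\langle X_xP_x+P_xX_x\rangle=0.$$

Wick's rule gives, at the same order,

$$\langle n_x^2\rangle=\nu_h(2\nu_h+1),\qquad\langle n_xn_{x'}\rangle=\nu_h^2+g_h^2.\tag{36}$$

Take $O$ in (34) to be a single field. To first order in $\epsilon$ the vertices are evaluated by Wick's rule, which amounts to

$$n_xP_{x'}\to\nu_hP_{x'}-g_hP_x,\qquad n_xX_{x'}\to\nu_hX_{x'}+g_hX_x.$$

With $b_h=g_h-\nu_h$, Eq. (33) becomes $W_P\to-b_h(\alpha-h)P$ and $W_X\to-b_h(\beta-h)X$. To first order, the two-point function is therefore $(1-\epsilon\nu_h)$ times the propagator (26) with

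$$\alpha\to\alpha+\epsilon b_h(\alpha-h),\qquad\beta\to\beta+\epsilon b_h(\beta-h).\tag{37}$$

At $h=0$ this is Oguchi's renormalization of the frequency [4].

At equal times, (37) changes $G_{XX}=\frac12\sqrt{\alpha/\beta}$ by the relative amount $\frac12\epsilon b_h(h/\beta-h/\alpha)$. This is bounded and tends to zero almost everywhere as $h\to0$. Since $(1-\gamma)^{-1/2}$ is integrable for $d\ge2$, it drops out by dominated convergence. The same holds for $G_{PP}$. In the limit $h\to0$ we get

$$\langle X_x^2+P_x^2\rangle=(1-\epsilon\nu)(2\nu+1)+O(\epsilon^2),\qquad\langle X_xX_{x'}-P_xP_{x'}\rangle=2g(1-\epsilon\nu)+O(\epsilon^2).\tag{38}$$

Here $g=\frac12\int_{\bf k}\gamma^2/\sqrt{1-\gamma^2}$, so that $g-\nu=b$ by (10).

The last relation in (6), with (36) and (38), gives

$$2\langle n_x\rangle+1=(1-\epsilon\nu)(2\nu+1)+\epsilon\nu(2\nu+1)+O(\epsilon^2)=2\nu+1+O(\epsilon^2).$$

Hence $M=S-\nu+O(S^{-2})$. Finally, (7) gives for the bond energy

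$$\langle{\bf S}_x\cdot{\bf S}_{x'}\rangle=-S^2+S\big[-2g(1-\epsilon\nu)+2\nu-\epsilon(\nu^2+g^2)\big]+O(\epsilon)=-(S+b)^2+O(1/S),$$

which completes the proof of (9).

**Table I.** Large-$S$ behaviour of the 2D-AF Heisenberg model.

| | BRG [1] | Earlier bounds [13,14] | Exact (this work) |
|---|---|---|---|
| $e$: coefficient of $S$ | $0$ | between $-0.5$ and $0$ | $-0.3159$ |
| $e$: constant term | $-0.0446$ | undetermined | $-0.0125$ |
| $M$: constant term | $-0.2$ | between $-0.354$ and $0$ | $-0.1966$ |
| $M$: coefficient of $1/S$ | $0.06$ | undetermined | $0$ |
| Higher orders | uncontrolled | undetermined | all fixed by (34) |
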